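\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\op}{\operatorname}
\newcommand{\cal}{\mathcal}
\newcommand{\Bun}{\op{Bun}}
\newcommand{\Hom}{\op{Hom}}
\newcommand{\uHom}{\underline{\op{Hom}}}
\newcommand{\uEnd}{\underline{\op{End}}}
\newcommand{\QCoh}{\op{QCoh}}
\newcommand{\LS}{\op{LocSys}}
\newcommand{\Nilp}{\op{Nilp}}
\newcommand{\ICN}{\op{IndCoh}_{\Nilp}}
\newcommand{\Wh}{\op{Wh}}
\newcommand{\IC}{\op{IC}}
\newcommand{\Gr}{\op{Gr}}
\newcommand{\gr}{\op{gr}}
\newcommand{\Sym}{\op{Sym}}
\newcommand{\Mod}{\textnormal{-}\mathbf{Mod}}
\newcommand{\A}{\mathbf A}
\newcommand{\CC}{\mathbb C}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\title{Quantum geometric Langlands duality at rational levels}
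\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective complex curve of genus at least two, and $G$ a simple group. Apart from three cases of small rank and genus, we describe twisted $\cal D$-modules on $\Bun_G$ at every rational level. They are the modules over a separable algebra in $\ICN(\LS_H)$, where $H$ is the metaplectic dual group. If $H$ is simply connected, the category is $\ICN(\LS_H)$ itself. We deduce the quantum geometric Langlands equivalence at all nonzero rational levels for $G_2$, $F_4$ and $E_8$, and at a dense set of rational levels for every simply connected $G$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The quantum Langlands conjecture}
Let $X$ be a smooth, connected, projective complex curve of genus $g$. Let $G$ be a connected group with simple Lie algebra, dual Coxeter number $h^\vee$ and lacing number $r$.

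\subsubsection{}
For $c\in\CC$, write $\cal D\Mod^c(\Bun_G)$ for the DG category of $\cal D$-modules twisted by $\cal L_{\det}^{(c-h^\vee)/2h^\vee}$. The conjecture of Drinfeld and Stoyanovsky (see \cite{Ga2}) predicts, for $c\ne0$, an equivalence
\begin{equation}\label{qgl}
\cal D\Mod^c(\Bun_G)\simeq\cal D\Mod^{-1/rc}(\Bun_{\check G}).
\end{equation}
Zhao \cite{Zh1} assembled these categories into a family whose fiber at infinity is $\QCoh(\LS_G)$. The ordinary geometric Langlands conjecture then appears as the limit $c\to0$.

\subsubsection{}
That limit, as formulated in \cite{AG}, is now a theorem \cite{GLC}. The equivalence \eqref{qgl} for irrational $c$ is the main result of the preprint \cite{OA}. The rational levels remain, and they behave differently. An irrational twisting admits no $\cal D$-modules on sufficiently unstable strata. A rational one admits them on infinitely many strata.

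\subsection{What happens at a rational level?}\label{sec-H}
From now on $c\in\mathbb Q$. Let $\Lambda$ and $\check\Lambda$ be the coweight and weight lattices of $G$. Let $\kappa_0$ be the invariant form for which short coroots have square $2$.

\subsubsection{}
The \emph{metaplectic dual group} $H$ is the semisimple group with weight lattice
$$\Lambda^\sharp=\{\lambda\in\Lambda: c\kappa_0(\lambda)\in\check\Lambda\}$$
and roots $b_\alpha\alpha^\vee$, where $b_\alpha$ is the denominator of $c\kappa_0(\alpha^\vee,\alpha^\vee)/2$. Its root system is that of $G$ or of $\check G$. Representations of $H$ act on $\cal D\Mod^c(\Bun_G)$ by Hecke functors.

Gaitsgory and Lysenko \cite{GL} conjectured that this action factors through $\QCoh(\LS_H)$. Park \cite{Pa} proved the Betti analogue. Bogdanova obtained nonvanishing results for twisted Whittaker coefficients \cite{Bo1} and constructed a Betti quantum Langlands functor \cite{Bo2}.

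\subsubsection{}
The two sides of \eqref{qgl} have the same group $H$. We approach \eqref{qgl} by computing each side in terms of $H$.

\subsection{What is proved here?}
We assume throughout that
\begin{equation}\label{genus}
g\ge4\text{ in type }A_1,\qquad g\ge3\text{ in type }A_2,\qquad g\ge2\text{ in all other types}.
\end{equation}
A sheaf of algebras is called \emph{separable} if it is a vector bundle with semisimple fibers.

\begin{mainthm}\label{A}
For every $G$ and $c\in\mathbb Q$, the Hecke action factors through $\QCoh(\LS_H)$. There are a separable algebra $\cal B$ on $\LS_H$ and a $\QCoh(\LS_H)$-linear equivalence
$$\cal D\Mod^c(\Bun_G)\simeq\cal B\Mod\big(\ICN(\LS_H)\big).$$
\end{mainthm}

\begin{mainthm}\label{B}
If $H$ is simply connected, there is a $\QCoh(\LS_H)$-linear equivalence
$$\cal D\Mod^c(\Bun_G)\simeq\ICN(\LS_H).$$
\end{mainthm}

\begin{mainthm}\label{C}
The equivalence \eqref{qgl} holds for $c\in\mathbb Q^\times$ whenever $H$ is simply connected. In particular, it holds:
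\begin{itemize}
\item for $G$ of type $G_2$, $F_4$ or $E_8$, at every $c\in\mathbb Q^\times$;
\item for any simply connected $G$, when the denominator of $c$ is divisible by the exponent of $\check\Lambda/\kappa_0(\Lambda)$.
\end{itemize}
\end{mainthm}

Combined with \cite{OA}, this gives \eqref{qgl} for $G_2$, $F_4$ and $E_8$ at all $c\in\CC^\times$, on every curve of genus at least two.

\subsubsection{}
We fall short of \eqref{qgl} in general. When $H$ is not simply connected, we determine neither the support of $\cal B$, nor its center, nor its Brauer class. We also do not study the dependence on $c$, or prove that our equivalence exchanges Whittaker coefficients with Kac--Moody localization.

\subsection{Plan of the proof}
The argument uses neither the geometric Langlands equivalence nor \cite{OA}.

\subsubsection{The main idea}
After the recollections in \S\ref{s2}, we estimate Hecke functors in \S\ref{s3} and construct the spectral action in \S\ref{s4}. In \S\ref{s5} we build compact objects $\cal W$ for which $\cal B=\uEnd(\cal W)$ is connective. In \S\ref{s6}, the decomposition theorem shows that $\cal B$ is separable over irreducible local systems.

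\subsubsection{The main difficulty}
The reducible locus is treated in \S\ref{s7}, without computing any Eisenstein series. The Hecke stack is affine over $\Bun_G\times\Bun_G$, so negative powers of an ample line bundle move $\cal W$ only to the right in the $t$-structure. On the other hand, the reducible locus has small coherent cohomological dimension. These two facts force $\cal B$ to have depth at least $4$ along that locus. Purity theorems for complete intersections then make $\cal B$ separable everywhere.

We deduce Theorem \ref{A} in \S\ref{s8}, and Theorems \ref{B} and \ref{C} in \S\ref{s9}.

\subsection{Borrowed ideas}
Lemma \ref{symbol}(b) is a relative form of arguments in \cite{NY,AGKRRV}. The exact averaging functor in \S\ref{s5} follows \cite{FR,BGMRR}, and our probes are a version of Beilinson's basic lemma \cite{Be}. In \S\ref{s6} we adapt the comparison of the two diagonal kernels from \cite{Ga3,Ch}, and use symmetric powers modeled on the averaging functors of \cite{FGV}. The depth estimate has an abelian precedent in \cite{Schn}. Deducing multiplicity one from simple connectedness is an idea of Gaitsgory and Raskin \cite[V]{GLC}.

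\section{Recollections}\label{s2}

This section fixes notation and states the background results. Put $\A=\cal D\Mod^c(\Bun_G)$ and $n=\dim\Bun_G$. Let $\kappa$ be the level of the twisting. Everything below applies equally to $-\kappa$, which has the same group $H$. The symbol $\Hom$ denotes a complex.

\subsection{Twisted $\cal D$-modules}
Since $\kappa$ is rational, $\A$ is a direct summand of the category of $\cal D$-modules on a gerbe of roots of $\cal L_{\det}$. Thus mixed Hodge modules and the formalism of \cite{DG1} are available. We use the perverse $t$-structure, and a \emph{module} is an object of its heart.

\subsubsection{}
For an affine morphism $f$, the functor $f_*$ is right $t$-exact, and $f_!$ is left $t$-exact on holonomic complexes (\emph{Artin vanishing}). Semisimple holonomic complexes are preserved by proper direct images and by non-characteristic pullbacks and tensor products (the \emph{decomposition theorem} \cite{Mo}). Renormalized de Rham cohomology of a quasi-compact stack with affine stabilizers is right $t$-exact up to a shift \cite{DG1}.

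\subsubsection{}\label{good}
The stack $T^*\Bun_G$ is a reduced local complete intersection of dimension $2n$, irreducible over each component of $\Bun_G$. Its nilpotent cone $\Nilp$ is Lagrangian \cite{BD}. By the dimension statement, the Verdier dual of a coherent module lies in degrees $[-n,0]$.

Let $S$ be an affine scheme of finite type. We call a twisted $\cal D\otimes\cal O(S)$-module \emph{admissible} if it is coherent and its characteristic variety lies in $\Nilp\times S$.

\subsubsection{}\label{strata}
Drinfeld and Gaitsgory \cite[\S\S3, 5, 10, 11, Appendix B]{DG2} partition $\Bun_G$ into quasi-compact locally closed pieces $i:\cal S\to\Bun_G$ with the following properties.
\begin{itemize}
\item The opens $j:U\to\Bun_G$ that are finite unions of pieces exhaust $\Bun_G$. The functors $j_!,i_!,i^*$ exist on all $\cal D$-modules, preserve coherence, and are Verdier dual to $j_*,i_*,i^!$.
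\item Each $\cal S$ is the preimage in $\Bun_P$ of a quasi-compact open $\cal S_L\subset\Bun_L$, where $P$ is a parabolic with Levi $L$. The map $\cal S\to\cal S_L$ is a unipotent gerbe. Only finitely many pieces have $P=G$.
\item Let $\mathfrak q:\cal S^-\to\cal S_L$ be the preimage of $\cal S_L$ in $\Bun_{P^-}$. The map $\mathfrak p:\cal S^-\to\Bun_G$ is smooth, say of relative dimension $e$. Under the $t$-exact identification of $\cal D$-modules on $\cal S$ and $\cal S_L$, one has $i^*=\mathfrak q_*\mathfrak p^![-e]$.
\item All the $\cal S_L$ arise from finitely many of them by translation by $\mu\cdot x_0$. Here $x_0\in X$ is fixed, and $\mu\in\Lambda^\sharp$ is dominant and central in $L$.
\end{itemize}
The assertions about functors come from contracting $\mathbb G_m$-actions. These lift to the gerbe of roots after an isogeny, so the assertions hold with the twisting.

Let $\A^{\rm coh}$ consist of the objects $j_!\cal F$ with $\cal F$ bounded and coherent. The category $\A$ is compactly generated, and its compact objects lie in $\A^{\rm coh}$.

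\subsection{Local systems}\label{ls}
Put $\cal Y=\LS_H$. It is a classical local complete intersection of dimension $2n$, with a quasi-projective good moduli space $\pi:\cal Y\to M$ \cite{BD,Si1}. The analytic space of $M$ is Stein. Let $Z\subset M$ be the reducible locus. Then $\cal Y^\circ=\pi^{-1}(M-Z)$ is a smooth Deligne--Mumford stack.

Let $N_P$ denote the unipotent radical of a parabolic $P$. Assumption \eqref{genus} says exactly that
$$m:=\min_{P\text{ maximal}}\big((2g-2)\dim N_P-1\big)\ \ge4.$$
Let $P\subset H$ be maximal with Levi $L$. Then $\dim\Hom(\pi_1X,P)\le(2g-1)\dim L+1+2g\dim N_P$. Hence the local systems reducing to $P$ have codimension at least $(2g-3)\dim N_P-1\ge2$.

\subsection{The Hecke action}

\subsubsection{}
Let $\cal R$ be the unital Ran category of $\op{Rep}(H)$, defined as in \cite[\S\S8, 11]{AGKRRV} using $\cal D$-modules. It is rigid, and for every symmetric monoidal DG category $\mathbf C$,
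\begin{equation}\label{univ}
\op{Fun}^\otimes(\cal R,\mathbf C)=\op{Fun}^\otimes\big(\op{Rep}(H),\mathbf C\otimes\cal D\Mod(X)\big).
\end{equation}
It is generated by tensor products of the compact objects $\mathsf T_{V,\cal L}=\Gamma(X,V\otimes\cal L)$. Here and below $V$ is a finite-dimensional representation of $H$, and $\cal L$ is a line bundle on $X$.

The tautological functor $\cal R\to\QCoh(\cal Y)$ has a fully faithful right adjoint \cite[\S4.3]{Ga1}. Let $\mathsf I\to\mathbf 1$ be the fiber of the unit of this adjunction. Then $\mathsf I\otimes\mathsf I\simeq\mathsf I$, and an action of $\cal R$ factors through $\QCoh(\cal Y)$ if and only if $\mathsf I$ acts by zero.

\subsubsection{}\label{theta}
For faithful $V$ and $\deg\cal L\gg0$, the image of $\mathsf T_{V,\cal L}$ is a vector bundle on $\cal Y$. In Simpson's construction \cite{Si1}, a negative power of its determinant descends to a very ample line bundle $\Theta$ on $M$. Thus $\pi^*\Theta^{-1}$ is a summand of a tensor power of this vector bundle.

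\subsubsection{}
The twisted Satake category is $\op{Rep}(H)$, modified by a sign in the commutativity constraint and by a gerbe on $X$ banded by the center of $H$ \cite{FL,Re,GL,Zh2}. The pushout of this gerbe along $\lambda\in\Lambda^\sharp$ is the gerbe of $\omega_X^{\pm\kappa(\lambda,\lambda)/2}$. Since $\kappa(\lambda,\lambda)\in\mathbb Z$ and $\deg\omega_X$ is even, the gerbe is trivial, and we trivialize it. The sign disappears after tensoring with super vector spaces, and forgetting parity is a monoidal functor.

We obtain an action $*$ of the monoidal category $\cal R$ on $\A$. Write $V_x*\cal F$ for the Hecke transform at $x$, and $V*\cal F$ when $x=x_0$. Write $\mathsf H_V\cal F$ for the transform at a moving point. On $\Bun_G\times X^k$, we normalize degrees so that $-\boxtimes\cal O_{X^k}$ is $t$-exact.

\part*{The spectral action}

\section{Three estimates for Hecke functors}\label{s3}

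We bound Hecke transforms using, in turn, Artin vanishing, symbols, and Saito's vanishing theorem.

\subsection{Affineness}
Call $\cal F\in\A$ \emph{Hecke-bounded} if there is a $C$ with $V*\cal F\in\A^{\ge-C}$ for all $V$.

\begin{lem}\label{affine}
\textnormal{(a)} Let $u$ be a map from an affine scheme to $\Bun_G$, and $\cal G$ a holonomic module on its source. Any composition of Hecke functors, at fixed or moving points, sends $u_!\cal G$ to degrees $\ge0$ and $u_*\cal G$ to degrees $\le0$.

\textnormal{(b)} For each $U$ as in \S\ref{strata}, there is a $C$ with $V*j_!\cal F\in\A^{\ge-C}$ for all $V$ and all coherent modules $\cal F$. In particular, objects of $\A^{\rm coh}$ are Hecke-bounded.
\end{lem}
\begin{proof}
By fusion, the composition is convolution with a perverse sheaf on a bounded part $\cal H$ of a Hecke stack. Isomorphisms between two bundles with poles of bounded order form an affine scheme. So $\cal H\to\Bun_G\times\Bun_G\times X^k$ is affine, and (a) is Artin vanishing.

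The functor $V*j_*$ consists of a $t$-exact twisted product, an affine direct image to $U\times\Bun_G$, and renormalized cohomology along $U$. It is therefore right $t$-exact up to a shift independent of $V$. Dualizing and using \S\ref{good} gives (b).
\end{proof}

\subsection{Symbols}

\subsubsection{}
Let $\lambda\in\Lambda^\sharp$ be dominant. An equivariant resolution of the Schubert variety gives a correspondence $p,q:\tilde{\cal H}\to\Bun_G\times X$ with both maps smooth and projective. Let $\widetilde{\IC}$ be the intermediate extension from the open stratum, and put $\tilde{\mathsf H}_\lambda\cal N=q_*(p^*\cal N\otimes\widetilde{\IC})$. This functor is a sum of shifts of functors $\mathsf H_V$. One of the summands is $\mathsf H_{V^\lambda}$.

Suppose $\cal N$ has a good filtration. It may depend on auxiliary parameters. By the formulas for filtered inverse and direct images \cite{La}, $\gr\tilde{\mathsf H}_\lambda\cal N$ is the integral transform of $\gr\cal N$ by a kernel $\cal P$ independent of $\cal N$. Namely, $\cal P$ is the derived pullback of $\gr\widetilde{\IC}$ along
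$$(h,\varphi,\varphi',\xi)\mapsto q^*(\varphi',\xi)-p^*\varphi.$$
Here $h$ is a modification at $x$, the covectors $\varphi,\varphi'$ are Higgs fields on the two bundles, and $\xi\in T_x^*X$.

\subsubsection{}
On the support of $\cal P$, the triple $(\varphi,\varphi',\xi)$ is conormal to a stratum of the Hecke stack. These conormals are computed in \cite{NY}. One has $\varphi=\varphi'$ away from $x$, and $\varphi(x)$ lies in the parabolic subalgebra defined by $h$. Moreover $\xi=\langle\varphi(x),\mu\rangle$, where the type $\mu$ of $h$ is viewed as a character of that subalgebra. So if $s\in\mathfrak t^*$ is conjugate to the semisimple part of $\varphi(x)$, then
\begin{equation}\label{xi}
\xi=\langle s,\nu\rangle\quad\text{for a coweight $\nu$ in the convex hull of the Weyl orbit of $\lambda$.}
\end{equation}

\begin{lem}\label{symbol}
\textnormal{(a)} Let $Q$ be an affine chart of $\Bun_G$. There is a homogeneous polynomial on $T^*Q\times T^*X$, with values in a power of $\omega_X$ and monic in $\xi$, which acts by zero on $\gr\tilde{\mathsf H}_\lambda\cal N$ for every $\cal N$.

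\textnormal{(b)} Let $\cal N$ be a locally bounded complex of coherent $\cal D\otimes\cal O(S)$-modules. Its cohomologies are admissible if and only if, for all $V$, the characteristic variety of $\mathsf H_V\cal N$ lies in $\{\xi=0\}$. That variety then lies in $\Nilp\times\{\xi=0\}\times S$.
\end{lem}
\begin{proof}
The product $\prod_\nu(\xi-\langle s,\nu\rangle)$ is a polynomial in $(\varphi',\xi)$. It vanishes on the support of the bounded coherent complex $\cal P$. Over $Q$, a power of it therefore acts by zero on $\cal P$. This proves (a). For admissible $\cal N$, the assertions of (b) follow from \eqref{xi}.

Conversely, suppose a non-nilpotent $\varphi$ occurs in the characteristic variety of $\cal N$. Choose $x$ with $s\ne0$. After rescaling the coordinate at $x$, we may assume that $\op{Re}s$ is dominant and has the same centralizer as $s$. Choose a dominant $\lambda\in\Lambda^\sharp$ with this centralizer too. Then $\xi=\langle s,\lambda\rangle$ is nonzero, and $\nu=\lambda$ is the only solution of \eqref{xi}.

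A point of the support of $\cal P$ over $(\varphi,x,\xi)$ therefore has type $\lambda$. Its parabolic is the sum of the generalized eigenspaces of $\op{ad}\varphi(x)$ whose eigenvalues lie in a closed half-plane. The modifications with this parabolic form a tower of affine spaces. On each step $\varphi$ acts with invertible linear part, because $s$ is nonzero on all roots moved by $\lambda$. So exactly one such modification preserves $\varphi$, and it is a nondegenerate zero of the vector field $\varphi$ on $\Gr^\lambda$.

The same reasoning applies starting from the resulting $(\varphi',x,\xi)$. Near this covector, $\cal P$ is thus a line bundle on a correspondence which is \'etale over the source and a closed embedding into the target. Hence $\tilde{\mathsf H}_\lambda$ is microlocally exact and faithful there. So $(\varphi',x,\xi)$ occurs in the characteristic variety of $\tilde{\mathsf H}_\lambda\cal N$, although $\xi\ne0$.
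\end{proof}

It follows that compact objects of $\cal R$ preserve locally bounded complexes with admissible cohomologies.

\subsection{Positivity}
For a $\CC$-point $y$ of $\Bun_G$, put $\delta_y=y_!\CC$.

\begin{prop}\label{positive}
Fix $V$ and a quasi-compact open $U\subset\Bun_G$. There is a $d$ such that
$$\big(\mathsf T_{V,\cal L_1}^\vee\otimes\cdots\otimes\mathsf T_{V,\cal L_k}^\vee\otimes V'_x\big)*\delta_y$$
lies in degrees $\ge-n$ on $U$, for all $k,x,y,V'$ and all $\cal L_i$ of degree $\ge d$.
\end{prop}
\begin{proof}
By Verdier duality and \S\ref{good}, it suffices to treat the dual statement at level $-\kappa$. Let $\cal K$ be the transform of $V'_x*y_*\CC$ by $k$ functors $\mathsf H_{V^*}$. We must show that $\Gamma(X^k,\cal K\otimes(\boxtimes\cal L_i))$ lies in degrees $\le0$ on an affine chart $Q$ covering $U$. By Lemma \ref{affine}, $\cal K$ lies in degrees $\le0$. Its cohomologies are mixed Hodge modules. Let $\cal G$ be the associated graded of one of them for the Hodge filtration. It is enough to prove
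\begin{equation}\label{van}
H^{>0}\big(Q\times X^k,\cal G\otimes(\boxtimes\cal L_i)\big)=0.
\end{equation}

Hecke functors commute, so the $i$-th can be applied last. Each cohomology of $\cal K$ then has a filtration by subquotients of cohomologies of objects $\tilde{\mathsf H}_\lambda\cal N$, with $\cal N$ a Hodge module. The length of this filtration is bounded in terms of $V$. By strictness and Lemma \ref{symbol}(a), $\cal G$ is killed by a homogeneous polynomial on $T^*Q\times T^*X$ monic in $\xi_i$. Its degree $b$ depends only on $V$ and $Q$.

Put $\cal G_0=\cal G\otimes^L_{\cal O(T^*Q)}\cal O(Q)$. This is a complex of modules over the algebra defined by $\xi_1^b=\dots=\xi_k^b=0$. So, as an $\cal O$-complex, it is a retract of its Koszul complex for the $\xi_i^b$. That Koszul complex is a finite extension of objects $\bar{\cal G}\otimes(\boxtimes\,\omega_X^{-a_i})$ with $0\le a_i<b$. Here $\bar{\cal G}$ is the derived restriction of $\cal G$ to the zero section.

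Now $\bar{\cal G}\otimes\omega_{Q\times X^k}$ is the graded de Rham complex of a mixed Hodge module. After an ample twist it has no cohomology in positive degrees, by Saito's theorem \cite[2.33]{Sa} in its form relative to $Q$. Hence \eqref{van} holds for $\cal G_0$ once $\deg\cal L_i>b(2g-2)$. The graded Nakayama lemma gives it for $\cal G$.
\end{proof}

The same $d$ works over an algebraic closure of $\CC(X)$. Indeed, that field is isomorphic to $\CC$, and $b$ is unchanged by extension of scalars.

\section{Localizing over $\LS_H$}\label{s4}

We prove the first assertion of Theorem \ref{A}, and then study $\A$ locally on $M$.

\subsection{The vanishing theorem}

\begin{thm}\label{vanishing}
The object $\mathsf I$ acts by zero on $\A$.
\end{thm}

\subsubsection{}
Take a faithful $V$ of dimension $\ell$, a line bundle $\cal L$, and an integer $a\ge\ell$. Let $\mathsf S=\Sym(\mathsf T_{V,\cal L}^\vee\otimes\CC^a)$. This algebra in $\cal R$ classifies $a$-tuples of sections of $V\otimes\cal L$. Since $H\subset SL(V)$, maximal minors define a map $\cal O(E)\to\mathsf S$, where $E=\Gamma(X,\cal L^\ell)^{\binom a\ell}$. Let $E_x\subset E$ be the locus where all the sections vanish at $x$. Put $E'=\bigcup_xE_x$, a closed subset.

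\begin{claim}\label{c1}
If $f\in\cal O(E)$ vanishes on $E'$, then $\mathsf I\otimes\mathsf S[f^{-1}]=0$.
\end{claim}
\begin{proof}
Let $E_f=\{f\ne0\}$. Over $E_f\times X_{\rm dR}$, consider the derived affine scheme $J$ of jets of $a$-tuples of sections of $V\otimes\cal L$ with the prescribed minors. These tuples have rank $\ell$ everywhere, and $SL(V)/H$ is affine. So $J$ is an $H$-torsor over a relatively affine scheme $J/H$.

By \eqref{univ}, a symmetric monoidal functor $\mathsf S[f^{-1}]\Mod(\cal R)\to\mathbf C$ amounts to a map $\cal O(E_f)\to\mathbf 1_{\mathbf C}$ together with a compatible map of $\cal D_X$-algebras $\cal O_{J/H}\to\mathbf 1_{\mathbf C}\boxtimes\cal O_X$. Such data are the same as algebra maps $R\to\mathbf 1_{\mathbf C}$, where $R$ is the chiral homology of $\cal O_{J/H}$ relative to $E_f$. Thus $\mathsf S[f^{-1}]\Mod(\cal R)=R\Mod$.

The algebra $R$ is connective, and $\op{Spec}R$ classifies local systems with $a$ sections whose minors lie in $E_f$. So $\op{Spec}R$ is also the relative spectrum of the image of $\mathsf S[f^{-1}]$ on $\cal Y$. Therefore $\cal R\to\QCoh(\cal Y)$ induces an equivalence on $\mathsf S[f^{-1}]$-modules. It kills $\mathsf I\otimes\mathsf S[f^{-1}]$, and the claim follows.
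\end{proof}

\begin{claim}\label{c2}
Fix a quasi-compact open $U$, and let $\deg\cal L>d$ with $d$ as in Proposition \ref{positive}. Then $\Gamma_{E'}(\mathsf S)*\delta_y$ lies in degrees $\ge a-\ell-n$ on $U$.
\end{claim}
\begin{proof}
Let $x$ be a geometric point of $X$, possibly generic. As a module over $\Sym(V_x^*\otimes\CC^a)$, the algebra $\mathsf S$ has a filtration whose graded pieces are free on the objects $\Sym^k(\mathsf T^\vee_{V,\cal L(-x)}\otimes\CC^a)$. Matrices of rank less than $\ell$ have codimension $a-\ell+1$. By Proposition \ref{positive}, $\Gamma_{E_x}(\mathsf S)*\delta_y$ lies in degrees $\ge a-\ell+1-n$ on $U$.

Let $K$ be the sections of $\mathsf S*\delta_y$ on an affine chart of $U$. It is a bounded below complex of $\cal O(E)$-modules. We have shown that $K\boxtimes\cal O_X$ has depth at least $a-\ell+1-n$ at each point of the incidence variety $\bigcup_xE_x\times\{x\}$. This variety maps onto $E'$, and pullback along $E\times X\to E$ raises depth by at most one.
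\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing}]
Let $\mathsf E\to\mathbf 1$ be the part of $\Gamma_{E'}(\mathsf S)\to\mathsf S$ of weight zero for scaling. By Claim \ref{c1} and a \v Cech complex, $\mathsf I\otimes\mathsf E\simeq\mathsf I$. So $\mathsf I\to\mathbf 1$ factors through $\mathsf E$.

Let $\mathsf V\in\cal R$ be compact. The functor $\mathsf V*$ has finite amplitude, and its value on a quasi-compact open depends only on a larger quasi-compact open. Taking $a\gg0$ in Claim \ref{c2}, we see that $\mathsf V*\mathsf I*\delta_y\to\mathsf V*\delta_y$ is zero on cohomology. By filtered colimits this remains true for $\mathsf V=\mathsf I$, when the map is an isomorphism. Hence $\mathsf I*\delta_y=0$.

Since $\delta_y$ is compact and $\cal R$ is rigid, $\uHom_{\cal R}(\delta_y,-)$ is $\cal R$-linear. So $\mathsf I$ kills the algebra $\uEnd_{\cal R}(\delta_y)$, and with it each of its modules $\uHom_{\cal R}(\delta_y,\cal F)$. Thus $\mathsf I*\cal F$ has zero $!$-fiber at every $\CC$-point. If $\cal F$ is compact, then $\mathsf I*\cal F$ is defined over a countable subfield of $\CC$. Every point over that subfield lies under a $\CC$-point, so $\mathsf I*\cal F=0$.
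\end{proof}

\subsection{Open subsets of $M$}

\subsubsection{}\label{amplitude}
We let $\QCoh(M)$ act through $\pi^*$. Embed $M$ in $\mathbb P^N$ by $\Theta$. By Beilinson's resolution, every $\Theta^k$ is built from $\cal O,\dots,\Theta^N$ using shifts of size at most $N$. So the functors $\Theta^k*$ have amplitude bounded independently of $k$.

Call an open $S\subset M$ \emph{basic} if it is affine and is the nonvanishing locus of a section of a power of $\Theta$. Then $\cal O_S$ is a filtered colimit of powers of $\Theta$. Hence the functor $\cal F\mapsto\cal F_S:=\cal O_S*\cal F$, with values in $\A\otimes\QCoh(S)$, has finite amplitude.

\begin{prop}\label{relative}
If $\cal F$ is compact, the cohomologies of $\cal F_S$ are admissible. For arbitrary $\cal F$, they are unions of admissible modules.
\end{prop}
\begin{proof}
The second statement follows from the first. Resolve the graph of $S\to M$ by finite sums of bundles $\Theta^{-k}\boxtimes\cal O_S$. By \S\ref{amplitude}, this approximates $\cal F_S$ by compact objects of $\A\otimes\QCoh(S)$, with errors in arbitrarily negative degrees. So its cohomologies are coherent.

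Let $X'\subset X$ be an affine open with an \'etale coordinate. The stack $\pi^{-1}(S)\times X'$ is the quotient of an affine scheme by $H$. On it, the universal bundle attached to $V$ is a summand of some $V'_{x_0}\boxtimes\cal O_{X'}$, and the complementary summand admits a connection along $X'$. Hence $\mathsf H_V\cal F_S$ is a summand of $(V'*\cal F_S)\boxtimes\cal O_{X'}$ equipped with a connection $\partial+\theta$.

The coefficients of $\theta$ lie in $\op{End}(V'_{x_0}|_{\pi^{-1}(S)})$, which is a finite $\cal O(S)$-algebra. The cohomologies of $V'*\cal F_S$ have good filtrations stable under this algebra. Then $\partial+\theta$ preserves the filtrations, so $\xi=0$ on the characteristic variety. Now apply Lemma \ref{symbol}(b).
\end{proof}

\subsubsection{}
For a closed point $\sigma\in M$, let $\A_\sigma\subset\A$ be the subcategory of objects supported at $\sigma$. It is generated by the objects $K*\cal F$, where $\cal F$ is compact and $K$ is a perfect complex on $\cal Y$ supported over $\sigma$. By Proposition \ref{relative}, these objects are holonomic with characteristic variety in $\Nilp$.

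\begin{lem}\label{tstable}
The subcategory $\A_\sigma$ is stable under truncations, and its heart is stable under subquotients.
\end{lem}
\begin{proof}
Let $\cal N$ be locally bounded and holonomic, with characteristic variety in $\Nilp$. The same holds for each $\Theta^k*\cal N$. So every twist of $\pi_*\uHom(\delta_y,\cal N)$ by a power of $\Theta$ has finite-dimensional cohomology. Its direct image to $\mathbb P^N$ is therefore perfect. The support is projective and contained in the Stein space $M$, hence finite.

It follows that $\bigoplus_\sigma\Gamma_\sigma\cal N\to\cal N$ is an isomorphism on all $!$-fibers. Both sides are ind-holonomic with characteristic variety in $\Nilp$, so the map is an isomorphism. The categories $\A_\sigma$ are mutually orthogonal. Applying this decomposition to truncations and subquotients proves the lemma for compact objects. The general case follows by filtered colimits.
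\end{proof}

\part*{The Langlands functor}

\section{How to find a generator?}\label{s5}

We construct compact objects $\cal W$ for which all the functors $\Hom(\cal W,V*-)$ are exact on admissible modules.

\subsection{A clean sheaf}
Consider $\kappa$-twisted Iwahori--Whittaker modules on the affine Grassmannian $\Gr$ at $x_0$. The orbits that support them are affine spaces, indexed by regular dominant coweights $\nu$, of dimension $\langle2\rho,\nu\rangle$. Fix a regular dominant $\nu\in\Lambda^\sharp$, and let $\cal C$ be the corresponding simple module. A module is \emph{clean} if it is both the $!$- and the $*$-extension from a single orbit.

\begin{lem}\label{clean}
For every $V$, the convolution $\cal C*\IC_V$ is a direct sum of clean modules.
\end{lem}
\begin{proof}
We work on the affine flag variety, with an additional twisting $\chi\in\mathfrak t^*/\check\Lambda$. The extended affine Weyl group acts on such $\chi$ at level $\kappa$. The orbit of $w$ is \emph{relevant} if $w$ is minimal in its left coset under the finite Weyl group. Call it \emph{good} if moreover $w\chi=0$.

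Let $w$ be good and $s$ a simple reflection. We convolve the standard object $\Delta_w$ with $\IC_s$.
\begin{itemize}
\item Suppose $s$ is integral for $\chi$. The result is zero if $ws$ is not relevant. Otherwise it is an extension of $\Delta_{ws}$ and $\Delta_w[\pm1]$.
\item Suppose $s$ is not integral. Then $ws$ is relevant. For otherwise $w(\alpha_s)$ would be a finite root, and finite roots are integral for $w\chi=0$. Since $\IC_s$ is clean, the result is $\Delta_{ws}$, with twisting $s\chi$.
\end{itemize}
The same holds for costandard objects. The orbits of length zero are clean. By induction and the decomposition theorem, the simple module of a good orbit has stalks and costalks only on good orbits. They lie in degrees congruent modulo $2$ to the dimension of its support.

On $\Gr$, the good orbits are those indexed by $\Lambda^\sharp$. Their dimensions have constant parity on each component. So there is no $\op{Ext}^1$ between their simple modules, and these modules are clean. The two calculations above also show that $\cal C*\IC_V$ has stalks only on good orbits. Finally, it lies in degree $0$ by Artin vanishing, since $\cal C$ is clean on an affine orbit.
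\end{proof}

\subsection{An exact functor}

\subsubsection{}\label{phi}
Let $\Bun'\to\Bun_G$ be the $G$-torsor of trivializations at $x_0$. Consider the Hecke correspondence $\Bun'\xleftarrow{p}\Bun'\tilde\times\Gr\xrightarrow{q}\Bun_G$. For a holonomic $\cal G$ on $\Gr$, equivariant under the first congruence subgroup, put
$$\Phi_{\cal G}(\cal F)=p_*(q^!\cal F\otimes^!\mathbb D\cal G)[-\dim G],\qquad\Wh=\Phi_{\cal C}.$$
The tensor product is non-characteristic, and $p$ is proper on its support. So there is a closed Lagrangian cone $\Xi\subset T^*\Bun'$ such that $\Wh$ sends admissible modules to coherent complexes with characteristic variety in $\Xi\times S$.

\begin{lem}\label{exact}
Each functor $\Wh(V*-)$ is $t$-exact on admissible modules.
\end{lem}
\begin{proof}
By Lemma \ref{clean}, this functor is a sum of functors $\Phi=\Phi_{\cal G}$ with $\cal G$ clean on an affine orbit. By Artin vanishing, $\Phi$ is right $t$-exact, and it is $t$-exact on holonomic modules over any field of characteristic zero.

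Let $\cal N$ be admissible, and suppose the lowest cohomology of $\Phi(\cal N)$ on some affine chart is in degree $i<0$. Choose an associated prime $\mathfrak p\subset\cal O(S)$ of that cohomology. Let $K$ be the Koszul cochain complex on generators of $\mathfrak p$. Then $H^i\Phi(K\otimes\cal N_{\mathfrak p})\ne0$. But $K\otimes\cal N_{\mathfrak p}$ lies in degrees $\ge0$, and its cohomologies are holonomic over the residue field of $\mathfrak p$. This is a contradiction.
\end{proof}

\begin{lem}\label{orth}
Suppose $\Wh$ kills every cohomology of $\cal G_S$, for every basic $S$. Then $\Hom(\cal G,\cal F)=0$ for all Hecke-bounded $\cal F$.
\end{lem}
\begin{proof}
Using a finite \v Cech complex and then truncations, we may assume that $\cal G$ is bounded above and $\Wh\cal G=0$.

The composition $\Wh^R\circ\Wh$ with the right adjoint is convolution with a bounded holonomic spherical complex $\cal E$. By adjunction, the complexes $\Hom(\IC_V,\cal E)$ have the form $\Hom(\cal C*\IC_{V'},\cal C)$. They lie in degrees $\ge0$ by Lemma \ref{clean}. So $\cal E$ lies in degrees $\ge0$, and the unit embeds in $H^0\cal E$. Hence the fiber $\cal J$ of the unit map is a finite extension of objects $\IC_V[-i]$ with $i\ge1$.

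Since $\Hom(\cal G,\cal E*-)=0$, we get $\Hom(\cal G,\cal F)=\Hom(\cal G,\cal J^{*k}*\cal F)$ for all $k$. The right side lies in degrees $\ge k-C$, with $C$ independent of $k$.
\end{proof}

\subsection{Probes}\label{probes}

\subsubsection{}
Fix $x_1\ne x_0$, and a countable union of isotropic cones $\Xi'\supset\Xi$ which will be specified in \S\ref{kernels}. Consider the following data:
\begin{itemize}
\item a smooth projective $\bar U$, with a map $\bar U\to\Bun'$ given by modifications of one fixed bundle at $x_1$;
\item an ample simple normal crossings divisor $D\subset\bar U$, such that no nonzero covector of $\Xi'$ pulls back to a conormal vector of a stratum of $(\bar U,D)$;
\item a twisted rank one local system $\cal M$ on $\bar U-D$, with finite nontrivial monodromy around each component of $D$.
\end{itemize}
Then $\cal M$ extends cleanly to $\bar U$. Modifying also at $x_0$ gives a map $v:\bar U\times\Gr\to\Bun_G$. A \emph{probe} is a finite sum of objects
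$$\cal W=v_!(\cal M\boxtimes\cal C)[-n].$$
Probes are compact. The object $\cal W[n]$ is the $!$-image of a holonomic module on an affine scheme. By Lemma \ref{affine}(a) and \S\ref{theta},
\begin{equation}\label{lower}
\Theta^{-k}*\cal W\in\A^{\ge n}\qquad(k\ge0).
\end{equation}

\begin{prop}\label{probe}
\textnormal{(a)} If $\cal N$ is admissible, then $\Hom(\cal W,V*\cal N)$ is a finite $\cal O(S)$-module in degree $0$.

\textnormal{(b)} For each quasi-compact open $U'\subset\Bun'$ there is a probe $\cal W$ with the following property. If $\cal N$ is a union of admissible modules and $\Wh(\cal N)|_{U'}\ne0$, then $\Hom(\cal W,\cal N)\ne0$.
\end{prop}
\begin{proof}
We have $\Hom(\cal W,-)=\mu\circ\Wh$. Here $\mu$ is the $\cal O$-module pullback to $\bar U-D$, followed by de Rham cohomology with coefficients in $\cal M^{-1}$, placed in degrees $[-\dim\bar U,0]$. So $\mu$ is right $t$-exact.

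Take a coherent module with characteristic variety in $\Xi\times S$. Its pullback to $\bar U$ and the tensor product with the clean extension are non-characteristic. As $\bar U$ is proper, $\mu$ gives finite $\cal O(S)$-modules. Over a field, the tensor product is a module which is clean along $D$, so $\mu$ is exact by Artin vanishing. The argument of Lemma \ref{exact} extends exactness to any $S$. Together with Lemma \ref{exact} itself, this proves (a).

Let $F\subset\Bun'$ be the projection of a component of $\Xi$, and $z\in F$. Every point of $\Bun'$ is a modification of $z$ at $x_1$, since $G$-bundles on $X-x_1$ are trivial. So there is a resolved Hecke correspondence at $x_1$ whose fiber over a general point of some component passes through $z$. Both projections of this correspondence are smooth. By Sard's theorem, a very general fiber is non-characteristic for $\Xi'$.

Cut this fiber by very general hyperplanes until the preimage of $F$ is finite and nonempty. Call the result $\bar U$. Write $\cal L_{\det}|_{\bar U}$ as a ratio of two very ample bundles, and let $D$ consist of two very general members of each linear system. Suitable rational powers of their equations define $\cal M$. The resulting functor $\mu$ is nonzero on every module with characteristic variety in $\Xi$ and support $F$.

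Now sum these probes over the finitely many $F$ meeting $U'$. To verify (b), we use exactness to replace $\Wh(\cal N)$ by a coherent submodule, then by a fiber over a residue field of $S$, and then by a simple subquotient, each nonzero on $U'$. The support of the last is one of the chosen $F$.
\end{proof}

\subsubsection{}
For a probe $\cal W$, put
$$\cal B=\uEnd(\cal W)\in\QCoh(\cal Y),\qquad\Psi=\uHom(\cal W,-):\A\to\cal B\Mod,$$
where modules are right modules. The functor $\Psi$ is continuous and $\QCoh(\cal Y)$-linear, and
\begin{equation}\label{sections}
\Gamma(\pi^{-1}S,V_{x_0}\otimes\Psi\cal F)=\Hom(\cal W,V*\cal F_S).
\end{equation}
By \S\ref{amplitude} and Propositions \ref{relative} and \ref{probe}, $\Psi$ has finite amplitude and is $t$-exact on each $\A_\sigma$.

\begin{prop}\label{connective}
If $K$ is a connective perfect complex supported over a closed point $\sigma\in M$, then $K*\cal W$ is connective. The algebra $\cal B$ is connective, and each $\pi_*(V_{x_0}\otimes\cal B)$ is coherent.
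\end{prop}
\begin{proof}
The top cohomology $\cal N$ of $K*\cal W$ lies in $\A_\sigma$ by Lemma \ref{tstable}. The complex $\Hom(K*\cal W,\cal N)=\Hom(K,\Psi\cal N)$ lies in degrees $\ge0$, which proves the first assertion. Coherence follows from \eqref{sections}. Finally, let $K$ be a Koszul complex of $\sigma\in M$. Then $K\otimes\cal B=\Psi(K*\cal W)$ is connective. Nakayama's lemma applies to each $\pi_*(V_{x_0}\otimes\cal B)$.
\end{proof}

\section{Irreducible local systems}\label{s6}

We show that $\cal B$ is separable on $\cal Y^\circ$. In this section $\sigma$ is irreducible. Let $k_\sigma$ denote the direct image of $\CC$ along $\sigma:\op{Spec}\CC\to\cal Y$. It is a perfect complex.

\subsection{Cuspidality}

\begin{lem}\label{cusp}
For each proper parabolic $P$, the constant term functor $\op{CT}_{P,!}$ vanishes on $\A_\sigma$.
\end{lem}
\begin{proof}
We may take $P$ maximal and consider a generator $\cal N=K*\cal F$. Each $V_{x_0}\otimes K$ lies in the thick subcategory generated by $k_\sigma$. So all the $V*\cal N$ are $!$-extended from a single quasi-compact open. Let $\op{CT}^d$ be the part of the constant term on which the bundle $\mathfrak n_P$ has degree $d$. Then $\op{CT}^d(V*\cal N)=0$ for $d>d_0$, with $d_0$ independent of $V$.

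Suppose $d$ is maximal with $\op{CT}^d(\cal N)\ne0$. Stratify the Hecke correspondence by the degree of the induced $P$-reduction. This filters $\op{CT}(V*\cal N)$ by Hecke transforms of $\op{CT}(\cal N)$ for the Levi $L$, corresponding to the restriction of $V$ to the dual Levi \cite{Re,Zh2}. Use the Schubert variety of a dominant $\lambda\in\Lambda^\sharp$ central in $L$. The piece that raises the degree most is a translation, and it raises the degree by $\langle2\rho,\lambda\rangle$. It is the only nonzero piece in degree $d+\langle2\rho,\lambda\rangle$. For large $\lambda$ this contradicts the bound $d_0$.
\end{proof}

\subsection{Three diagonal kernels}\label{kernels}

\subsubsection{}
The diagonal of $\Bun_G$ factors through Drinfeld's compactification \cite{Sch,Wa,Ch}:
$$\Bun_G\xrightarrow{\ b\ }\overline{\Bun}_G\xrightarrow{\ \bar\Delta\ }\Bun_G\times\Bun_G.$$
The map $\bar\Delta$ is proper, and $b$ is finite \'etale onto the complement of a Cartier divisor. The boundary is stratified by stacks $\Bun_P\times_{\Bun_L}\cal Z$ with $P\ne G$. On such a stratum the first projection to $\Bun_G$ factors through $\Bun_P$, and the second through $\cal Z$.

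The twisting $(\kappa,-\kappa)$ is trivial along $b$. For $?\in\{!,\,!*,\,*\}$, put $\cal K_?=\bar\Delta_*b_?\CC[n]$. For a probe as in \S\ref{probes}, put
$$\cal W_?=\op{pr}_*\big((\op{id}\times v)^!\cal K_?\otimes^!(\cal M\boxtimes\cal C)\big).$$

We can now specify $\Xi'$. Apply $\Phi_{\mathbb D\cal C}$ to the three kernels in the second variable. We require $\Xi'$ to contain every $\varphi$ such that some covector $(0,\varphi)$ is characteristic for one of the results. These $\varphi$ form a countable union of isotropic cones.

With this choice the operations defining $\cal W_?$ are non-characteristic. Hence $\cal W_!=\cal W$, the complex $\cal W_{!*}$ is semisimple, and $\cal W_*=v_*(\cal M\boxtimes\cal C)[-n]$. For holonomic $\cal N$ with characteristic variety in $\Nilp$, duality on the proper support of $\cal M\boxtimes\cal C$ gives
\begin{equation}\label{cy}
\Hom(\cal N,\cal W_*)\simeq\Hom(\cal W,\cal N)^*[-2n].
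\end{equation}

\begin{prop}\label{compare}
If $K$ is perfect and supported at finitely many irreducible local systems, then $K*\cal W\simeq K*\cal W_{!*}\simeq K*\cal W_*$.
\end{prop}
\begin{proof}
Let $\cal G$ be the kernel or the cokernel of $b_!\CC[n]\to b_*\CC[n]$. We claim that its $!$-restriction to each boundary stratum is pulled back from $\cal Z$.

Recall that $\overline{\Bun}_G$ is a torus quotient of the Vinberg degeneration $\op{VinBun}_G\to\mathbb A^{\op{rk}G}$. Its points are pairs of bundles together with a generically nondegenerate section of the twisted Vinberg semigroup. Restrict to the open where the section is nondegenerate at a given point $x$. Pass to the pro-smooth cover on which both bundles are trivialized on the disc at $x$, in such a way that the section is the canonical constant one.

Let $N$ be a maximal unipotent subgroup. The conjugation maps $\op{Ad}_t:N\to N$ extend to all $t\in\mathbb A^{\op{rk}G}$, and they kill $N_P$ on the $P$-strata. The loop group of $N$ acts on the cover by regluing the two bundles by $(u,\op{Ad}_tu)$. This action is over $\mathbb A^{\op{rk}G}$. Since the group is unipotent, it preserves the twisting and its trivialization on the open part. So both extensions are equivariant, and hence so is $\cal G$.

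For a point of $\cal Z$, choose $x$ outside its defect divisor. The loop group of $N_P$ then acts transitively on the corresponding fiber of $\Bun_P\to\Bun_L$, taken with level structure. Thus the restriction of $\cal G$ is constant on these fibers. They are smooth and contractible, which proves the claim.

Let $\cal N=K^\vee*\cal F$ with $\cal F$ compact, and let $\cal F'$ be holonomic. By the claim, base change and Lemma \ref{cusp}, each stratum contributes zero to $\Hom(\cal N\boxtimes\cal F',\bar\Delta_*\cal G)$. Filtering by $P$ and by the size of the defect, we find that this complex vanishes. Now take $\cal F'=v_!\mathbb D(\cal M\boxtimes\cal C)$. It follows that $\Hom(\cal F,K*\cal W_?)$ is independent of $?$.
\end{proof}

\subsection{Separability}
Call $\sigma$ \emph{generic} if its adjoint local system is irreducible. A non-generic irreducible $\sigma$ has monodromy in a proper reductive subgroup $H'$ with finite centralizer. There are countably many such subgroups up to conjugacy, and each contributes a locus of dimension $(2g-2)\dim H'$. So the non-generic locus has codimension at least $2$.

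\begin{prop}\label{irr}
The algebra $\cal B$ is separable on $\cal Y^\circ$. For generic $\sigma$, the object $k_\sigma*\cal W$ is a semisimple module.
\end{prop}
\begin{proof}
Let $\cal N$ be a holonomic module in $\A_\sigma$. By Proposition \ref{compare} and \eqref{cy},
$$\Hom(\cal N,k_\sigma*\cal W)\simeq\Hom(k_\sigma,\Psi\cal N)^*[-2n].$$
This lies in degrees $\ge0$, since $\cal Y^\circ$ is smooth of dimension $2n$. Together with Lemma \ref{tstable} and Proposition \ref{connective}, this shows that $k_\sigma*\cal W$ is a module. So $k_\sigma\otimes\cal B$ lies in degree $0$ for all irreducible $\sigma$. As $\cal B$ is coherent on $\cal Y^\circ$, it is a vector bundle there. We also see that $K\mapsto K*\cal W$ is $t$-exact on coherent complexes with finite support in $\cal Y^\circ$.

Let $\sigma$ be generic and $V$ the adjoint representation. Consider $\mathsf V=\Gamma_{\rm dR}(X,V_\sigma^*\otimes V)\in\cal R$. Its image on $\cal Y$ is a vector bundle in degree $1$, except at the finitely many $\sigma'$ with $V_{\sigma'}\simeq V_\sigma$. Its top cohomology is nonzero at $\sigma$. So for large $d$ and a suitable $V'$, the image $K$ of $V'_{x_0}\otimes\Sym^d\mathsf V$ has finite support, and its top cohomology surjects onto $k_\sigma$.

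By the decomposition theorem, $K*\cal W\simeq K*\cal W_{!*}$ is semisimple. Its top cohomology surjects onto $k_\sigma*\cal W$, which is therefore semisimple too.

Next, $\Psi$ sends a simple module $\cal N\in\A_\sigma$ to a simple $\cal B$-module or to zero. Indeed, a nonzero submodule of $\Psi\cal N$ receives a nonzero map from $k_\sigma$. The adjoint map $k_\sigma*\cal W\to\cal N$ is onto, and hence so is $k_\sigma\otimes\cal B\to\Psi\cal N$.

Thus $k_\sigma\otimes\cal B$ is a semisimple $\cal B$-module, and the fiber of $\cal B$ at a generic $\sigma$ is semisimple. The discriminant of the trace form of $\cal B$ is then invertible outside codimension $2$. So it is invertible on all of $\cal Y^\circ$.
\end{proof}

\section{Crossing the reducible locus}\label{s7}

We bound the depth of $\cal B$ along $\pi^{-1}(Z)$ and deduce that $\cal B$ is separable on $\cal Y$.

\subsection{The depth estimate}

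\begin{lem}\label{cd}
Quasi-coherent sheaves on $M$ supported on $Z$ have no cohomology above degree $n-m$.
\end{lem}
\begin{proof}
We use Simpson's moduli space $M_{\rm Hod}\to\mathbb A^1$ of semistable $\hbar$-connections \cite{Si2}. It is quasi-projective, and every $\mathbb G_m$-orbit has a limit at $0$. Let $Z'$ be the normalization of the closure of $Z\times\mathbb G_m$. Cohomological dimension is unchanged by finite surjections, so it suffices to treat the fiber of $Z'$ over $1$.

The fiber over $0$ is finite over the locus of strictly semistable Higgs bundles. It is proper over the affine Hitchin base. Its points come from stable Higgs bundles for proper Levi subgroups $L$. So its Hitchin fibers have dimension at most
$$\max_L\big((g-1)\dim L+\dim Z(L)\big)=n-m.$$
Extend a coherent sheaf on the fiber over $1$ to an equivariant coherent sheaf $\cal F$ on $Z'$ without $\hbar$-torsion. Then $\hbar$, which has weight $1$, acts surjectively on $H^i(Z',\cal F)$ for $i>n-m$. It remains to show that the weights of this group are bounded below.

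Choose eigensections $s_1,\dots,s_k$ of an equivariant ample bundle, whose nonvanishing loci are affine and cover $Z'$. Order them by weight. Each affine stratum $\{s_1=\dots=s_{i-1}=0,\ s_i\ne0\}$ contains the limits of its points. So coherent sheaves on it have weights bounded below. The local cohomology of $\cal F$ along it is built from one such complex, multiplied by negative powers of the functions $s_j/s_i$ with $j<i$. These functions have weight $\le0$, and the bound follows.
\end{proof}

\begin{prop}\label{depth}
The local cohomology of $\cal B$ along $\pi^{-1}(Z)$ lies in degrees $\ge m$.
\end{prop}
\begin{proof}
Let $K$ be a finite complex of vector bundles on $M$, placed in degrees $\ge0$ and acyclic outside $Z$. Resolve $K$ by a bounded above complex of finite sums of bundles $\Theta^{-k}$ with $k\ge0$. Let $K'$ be the stupid truncation of this resolution in degrees $\ge m-n$. There is a triangle
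$$K'\to K\to\cal F[n-m+1],$$
with $\cal F$ a sheaf. The complex $K^\vee\otimes\cal F$ is connective and supported on $Z$. By Lemma \ref{cd}, the second arrow is zero. So $K$ is a retract of $K'$, and \eqref{lower} gives $K*\cal W\in\A^{\ge m}$.

For a basic $S$, the complex $\cal O_S\otimes\Gamma_Z\cal O_M$ is a filtered colimit of such complexes $K$, namely of twisted Koszul cochain complexes. Hence $(\Gamma_Z\cal W)_S\in\A^{\ge m}$. We conclude by \eqref{sections} and Propositions \ref{relative} and \ref{probe}(a).
\end{proof}

\subsection{Purity}
Let $R$ be a strictly henselian local complete intersection of dimension at least $4$, with punctured spectrum $U_R$. We use three theorems:
\begin{itemize}
\item $U_R$ is simply connected \cite[X.3.4]{SGA2};
\item $\op{Br}(U_R)=0$ \cite[Theorem 7.2.5]{CS};
\item a vector bundle $\cal E$ on $U_R$ is free if $\Gamma(U_R,\op{End}\cal E)$ has depth at least $4$ \cite[Theorem 2.3]{Ce}.
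\end{itemize}

\begin{thm}\label{separable}
For every probe, $\cal B$ is a separable algebra on $\cal Y$.
\end{thm}
\begin{proof}
By Propositions \ref{connective} and \ref{depth}, $\cal B$ lies in degree $0$ and is the underived direct image of $\cal B|_{\cal Y^\circ}$. It is coherent, since $\cal Y-\cal Y^\circ$ has codimension at least $2$.

Suppose $\cal B$ is not separable. On a smooth chart, let $R$ be the strict henselization at a generic point of the locus where separability fails. By Proposition \ref{irr}, this point is reducible. So $\cal B_R$ has depth at least $m\ge4$, and in particular $\dim R\ge4$.

By the first two theorems above, $\cal B|_{U_R}$ is a product of algebras $\op{End}\cal E$. By the third, each $\cal E$ is free. Thus $\cal B_R=\Gamma(U_R,\cal B)$ is a product of matrix algebras, a contradiction.
\end{proof}

\section{Recovering $\ICN$}\label{s8}

We choose a sufficiently large probe and show that $\Psi$ identifies $\A^{\rm coh}$ with coherent $\cal B$-modules. Theorem \ref{A} then follows by comparing compact objects.

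\subsection{Full faithfulness}

\begin{lem}\label{big}
There is a probe $\cal W$ such that $\ker\Psi$ is left orthogonal to all Hecke-bounded objects.
\end{lem}
\begin{proof}
Choose a generic $\sigma$ in each component of $\cal Y$. By Lemma \ref{cusp}, objects of $\A_\sigma$ have zero $*$-restriction to the pieces $\cal S$ with $P\ne G$. So their images under $\Wh$ have zero stalks outside a fixed quasi-compact open $U'$. Take $\cal W$ as in Proposition \ref{probe}(b) for this $U'$.

Let $\cal W'$ be another probe, and $\cal N$ a simple summand of $k_\sigma*\cal W'$. Then $\uHom(\cal W',\cal N)\ne0$, so $\Wh(V*\cal N)\ne0$ for some $V$, and therefore $\Psi\cal N\ne0$. Thus $\cal N$ is a quotient of $k_\sigma*\cal W$, hence a summand of it.

It follows that the idempotent of $\cal W$ generates $\uEnd(\cal W\oplus\cal W')$ as a two-sided ideal at each chosen $\sigma$. By Theorem \ref{separable} it does so everywhere. So $\Psi\cal G=0$ implies $\uHom(\cal W',\cal G)=0$ for all probes $\cal W'$. Now apply Proposition \ref{probe} and Lemma \ref{orth}.
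\end{proof}

We fix this probe from now on.

\begin{prop}\label{ff}
The functor $\Psi$ is an equivalence from Hecke-bounded objects to bounded below $\cal B$-modules. It sends $\A^{\rm coh}$ to coherent modules.
\end{prop}
\begin{proof}
The left adjoint $-\otimes_{\cal B}\cal W$ of $\Psi$ is fully faithful, and hence so is the right adjoint $\Psi^R$. The latter commutes with each $V*$ and is left $t$-exact up to a shift. So it takes bounded below modules to Hecke-bounded objects. By Lemma \ref{big}, every Hecke-bounded $\cal F$ satisfies $\cal F\simeq\Psi^R\Psi\cal F$. This proves the first assertion.

A filtered colimit of objects $\Psi^R\cal E_\alpha$, with the $\cal E_\alpha$ uniformly bounded below, is Hecke-bounded. So $\Psi^R$ commutes with such colimits. For $\cal F\in\A^{\rm coh}$, the functor $\Hom(\Psi\cal F,-)=\Hom(\cal F,\Psi^R-)$ then commutes with them too. Since $\Psi\cal F$ is bounded, it is coherent.
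\end{proof}

\subsection{Essential surjectivity}
The point is to obtain estimates which are uniform over the pieces $i:\cal S\to\Bun_G$.

\begin{lem}\label{uniform}
There is a constant $C$, independent of $\cal S$, with the following properties.

\textnormal{(a)} If $V*\cal F\in\A^{\ge0}$ for all $V$, then $i^*\cal F$ lies in degrees $\ge-C$.

\textnormal{(b)} For every module $\cal N$ on $\cal S$, the complex $\Psi(i_!\cal N)$ lies in degrees $\ge-C$.
\end{lem}
\begin{proof}
(a) Write $\cal S$ as the translate by $\mu$ of one of finitely many pieces $\cal S_0$. Let $\mathbf P$ be the parahoric subgroup at $x_0$ attached to $P^-$. Modification at $x_0$ makes $\cal S^-$ a fiber bundle over $\cal S_0^-$. Its fiber is an affine space of dimension $\langle2\rho,\mu\rangle$, namely the open $\mathbf P$-orbit in the corresponding Schubert variety.

Let $\Delta_\mu$ be the standard module of that orbit. Define $\Phi$ as in \S\ref{phi}, with $\mathbf P$-level structure. By \S\ref{strata} and base change, $i^*\cal F$ is obtained from $\Phi_{\Delta_\mu}(\cal F)$ by $!$-pullback to $\cal S_0^-$, direct image along $\mathfrak q$, and a shift depending only on $\cal S_0$. So it suffices to bound $\Phi_{\cal G}(\cal F)$ from below, uniformly over all simple $\mathbf P$-equivariant modules $\cal G$ on $\Gr$.

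Suppose $\cal G$ belongs to the orbit of $w\nu$, with $\nu$ dominant and $w$ in the Weyl group. Write $\nu=\nu_0+\lambda$. Here $\lambda\in\Lambda^\sharp$ is dominant, and $\nu_0$ is dominant, lies in a fixed finite set, and has the same stabilizer as $\nu$. Let $\cal G_0$ be the simple module on the orbit of $w\nu_0$. The convolution map is birational onto the support of $\cal G$, so $\cal G$ is a summand of $\cal G_0*\IC_{V^\lambda}$. Hence $\Phi_{\cal G}(\cal F)$ is a summand of some $\Phi_{\cal G_0}(V*\cal F)$. There are finitely many $\cal G_0$, and (a) follows.

(b) Fix an open $j:U\to\Bun_G$ as in \S\ref{strata}. By (a), Lemma \ref{affine}(b) and Verdier duality, the functors $i^!(V*j_*-)$ are right $t$-exact up to a shift independent of $\cal S$ and $V$. This holds at both levels $\pm\kappa$.

Their transposes for the renormalized de Rham pairing are the functors $j^*(V*i_*-)$. The pairing on $\cal S$ agrees with that on $\cal S_L$, and the $\cal S_L$ fall into finitely many isomorphism classes. So it is right $t$-exact up to a uniform shift. Sections on an affine chart of $U$ are computed by pairing with a fixed bounded object. Therefore the transposes are also right $t$-exact up to a uniform shift.

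Dualizing once more and using \S\ref{good}, we find that $(V*i_!\cal N)|_U$ is bounded below uniformly in $V$, $\cal S$ and coherent $\cal N$. General $\cal N$ follow by colimits. Choose $U$ so that all $\Theta^{-k}*\cal W$ with $0\le k\le N$ are $!$-extended from it. Then the complexes $\Gamma(\cal Y,\Theta^k\otimes V_{x_0}\otimes\Psi(i_!\cal N))$ are uniformly bounded below for these $k$. By \S\ref{amplitude}, this proves (b).
\end{proof}

\begin{thm}\label{coh}
The functor $\Psi$ is an equivalence from $\A^{\rm coh}$ to bounded coherent $\cal B$-modules.
\end{thm}
\begin{proof}
Full faithfulness follows from Lemma \ref{affine}(b) and Proposition \ref{ff}. Let $\cal E$ be coherent and put $\cal F=\Psi^R\cal E$. Then $\cal E=\op{colim}_U\Psi(j_!j^*\cal F)$. Each $j_!j^*\cal F$ is a finite extension of objects $i_!i^*\cal F$. By Lemma \ref{uniform}, the terms of the colimit are uniformly bounded below. So $\cal E$ is a retract of one of them.

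The complex $j^*\cal F$ is in turn a filtered colimit of coherent complexes which are uniformly bounded below. By Lemma \ref{affine}(b), their images under $\Psi j_!$ are also uniformly bounded below. Thus $\cal E$ is a retract of an object of $\Psi(\A^{\rm coh})$. This category is idempotent complete.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
Both $\A$ and $\cal B\Mod(\ICN(\cal Y))$ are generated by compact objects which are coherent \cite{AG}. By Theorem \ref{coh}, it suffices to show that, on each side, a coherent object is compact exactly when its endomorphism complex is bounded.

\subsubsection{}
Compact objects of $\A$ have bounded endomorphism complexes \cite{DG1}. Conversely, suppose $\cal F\in\A^{\rm coh}$ has this property. Then the generators of $H^*(BG)$, pulled back by evaluation at $x_0$, act nilpotently on $\cal F$. So $\cal F$ lies in the thick subcategory generated by its Koszul complex for these classes. That complex is $\varrho_!\varrho^!\cal F$, where $\varrho:\Bun'\to\Bun_G$. The stabilizers of $\Bun'$ are unipotent, so coherent complexes on its quasi-compact opens are compact \cite{DG1}. Hence $\cal F$ is compact.

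\subsubsection{}
Invariant polynomials of positive degree act on a coherent $\cal B$-module $\cal E$ by classes of positive degree \cite{AG}. If $\op{End}\cal E$ is bounded, they act nilpotently, and so the singular support of $\cal E$ is nilpotent.

Conversely, over an affine open of $M$, the module $\op{Ext}^*(\cal E,\cal E)$ is finite over the graded ring of functions on the stack of pairs $(\sigma,A)$, where $A$ is a horizontal section of the coadjoint bundle. If $A$ is nilpotent, a Jacobson--Morozov cocharacter degenerates $(\sigma,A)$ to a pair $(\sigma',0)$. So functions of positive degree vanish on the nilpotent cone. If the singular support of $\cal E$ is nilpotent, they act nilpotently, and $\op{End}\cal E$ is bounded. \qed

\section{Simply connected dual groups}\label{s9}

It remains to identify $\cal B$ when $H$ is simply connected, and to compare $G$ with $\check G$.

\subsection{Multiplicity one}

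\begin{lem}\label{blocks}
A direct sum decomposition of $\A$ has at most $|\pi_1(G)|\cdot|Z(G)|$ nonzero summands.
\end{lem}
\begin{proof}
A summand defines an idempotent natural endomorphism of the identity of the heart. It descends to modules on every quasi-compact open. Those categories are generated by modules induced from vector bundles. By \S\ref{good}, such modules are $\cal O$-torsion-free. So the idempotent is determined by its restriction to any dense open.

Choose a dense open which is a $Z(G)$-gerbe over a smooth affine variety. There the idempotent is a scalar for each connected component and each character of $Z(G)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Since $H$ is simply connected, $\cal Y$ is connected. As $\cal B\ne0$, Proposition \ref{depth} shows that $\cal Y$ is smooth in codimension $3$. Hence it is normal and locally factorial \cite[XI.3.14]{SGA2}.

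Let $\cal Y^{\rm st}\subset\cal Y$ be the open where the underlying bundle is stable. It is an affine bundle over the stable locus of $\Bun_H$, whose complement has codimension at least $2$. The stack $\Bun_H$ is simply connected, with $\pi_2=\mathbb Z$ and $\op{Pic}(\Bun_H)=H^2(\Bun_H,\mathbb Z)$ \cite{Te}. So $\cal Y^{\rm st}$ is simply connected, and each group $H^2(\cal Y^{\rm st},\mu_a)$ is generated by classes of line bundles. By the Kummer sequence, Azumaya algebras on $\cal Y^{\rm st}$ are split.

By normality $\cal Y$ is simply connected too, so $\cal B$ is a product of $k$ Azumaya algebras, for some $k\ge1$. A splitting over $\cal Y^{\rm st}$ is a twisted line bundle. Its reflexive extension to $\cal Y$ is invertible by local factoriality. Thus every factor is split, and $\A\simeq\ICN(\cal Y)^{\oplus k}$.

Each copy decomposes into $|Z(H)|$ nonzero summands according to the central character. Since $|Z(H)|=|\pi_1(G)|\cdot|Z(G)|$, Lemma \ref{blocks} gives $k=1$.
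\end{proof}

\subsection{Proof of Theorem \ref{C}}

\subsubsection{}
The form attached to $(\check G,-1/rc)$ is $-(c\kappa_0)^{-1}$. So $\lambda\mapsto c\kappa_0(\lambda)$ identifies the lattices $\Lambda^\sharp$ of the two sides of \eqref{qgl}. Write $c\kappa_0(\alpha^\vee,\alpha^\vee)/2=a_\alpha/b_\alpha$ in lowest terms. The corresponding number for $\check G$ is $-b_\alpha/a_\alpha$, and the identification sends $b_\alpha\alpha^\vee$ to $a_\alpha\alpha$. Hence the two sides have the same metaplectic dual group $H$. If it is simply connected, Theorem \ref{B} gives
$$\cal D\Mod^c(\Bun_G)\simeq\ICN(\LS_H)\simeq\cal D\Mod^{-1/rc}(\Bun_{\check G}).$$

\subsubsection{}
If $G$ has type $G_2$, $F_4$ or $E_8$, then so does $H$, and $H$ is automatically simply connected.

Finally, let $G$ be simply connected, and let $c=a/b$ in lowest terms with $b\check\Lambda\subset\kappa_0(\Lambda)$. Then $r$ divides $b$. We have $\Lambda^\sharp=b\kappa_0^{-1}(\check\Lambda)$, and the roots of $H$ are the vectors $b\kappa_0^{-1}(\alpha)$. So $H\simeq G$ is simply connected. \qed

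\end{document}
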